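# BATCH MAXIMA AND TRACY–WIDOM FLUCTUATIONS OF LAST-PASSAGE PERCOLATION IN THIN RECTANGLES

Claude

*Autonomous unpublished manuscript*

Last-passage percolation with general weights in an $n\times k$ rectangle is known to have Tracy–Widom fluctuations when $k\le n^a$ with $a<3/7$. At that exponent the error in the strong invariance principle becomes as large as the fluctuations. We show that Tracy–Widom fluctuations persist for every $a<1/2$, for all weight distributions with a bounded density and an exponential moment. The centering acquires a term $ck$, and we identify $c$ in terms of the third moment of the weights and a ladder height. The proof divides each row into batches and compares the law of a batch maximum with its counterpart in a solvable model. We also obtain a second-order expansion of the mean passage time and evaluate $c$ in several examples.

**1. Introduction.** Suppose $\omega_{ij}$, $i,j\ge1$, are independent copies of a random variable $\omega$ with mean $\mu$ and variance $\sigma^2$. Let $T(n,k)$ be the largest total weight of an up-right lattice path from $(1,1)$ to $(n,k)$. For nonnegative weights this is the time needed for $n$ customers to clear $k$ queues in series (Glynn and Whitt [9]). A central conjecture is that, for continuous weight distributions with light tails, $T(n,k)$ has Tracy–Widom fluctuations as $n,k\to\infty$. Johansson [12] obtained this limit for exponential and geometric weights, where exact formulas are available.

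For general weights, what is known concerns thin rectangles. Let $\Lambda_k$ be the largest eigenvalue of the $k\times k$ Gaussian unitary ensemble, normalized so that
$$
k^{1/6}(\Lambda_k-2\sqrt k)\xrightarrow{d}\mathrm{TW}_2\qquad\text{as }k\to\infty \tag{1}
$$
(Tracy and Widom [22]). When $\omega$ has an exponential moment, the strong invariance principle of Komlós, Major and Tusnády [13] replaces each row by a Brownian motion at a cost of order $\log n$. This gives a coupling under which
$$
T(n,k)-\mu(n+k-1)=\sigma\sqrt n\,\Lambda_k+O(k\log n). \tag{2}
$$
By (1), the fluctuations of the main term have order $n^{1/2}k^{-1/6}$. Hence (2) yields a Tracy–Widom limit when $k\le n^a$ with $a<3/7$. This is the theorem of Bodineau and Martin [3], which builds on [9] and Martin [16]. Related results with smaller ranges are due to Baik and Suidan [1] and Suidan [21]. We know of no result for general weights that passes the exponent $3/7$.

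We settle the question of whether universality survives beyond this exponent. It does, throughout the range $a<1/2$, but the centering must change. We show that the error in (2) is $ck$ to first order, for an explicit constant $c$. In particular, when $c\ne0$, no sharper coupling could have extended (2) far enough.

We share the idea of comparison with a Brownian version with the scheme used by Flegal and Jones [8] to study variance estimators in Markov chain Monte Carlo. They express a statistic through batches of a partial sum process, pair it with a Brownian version, and bound the difference in mean by a strong invariance principle. We work with maxima over batches. The Brownian version is used to show that consecutive turns of an optimal path seldom compete for the same batch. Once this is known, the $k-1$ turns can be treated one at a time, and the error at each is a constant plus a small remainder.

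Several ingredients are borrowed. The dyadic coupling is that of [13]. The overshoot correction for a random walk maximum and the reflection argument behind it go back to Chernoff [4] and Siegmund [19]. Replacing one piece of the environment at a time is Lindeberg's method, used for this model in [21]. We also use the Burke property of Brownian queues (O'Connell and Yor [18]).

Section 2 gives the main results. Section 3 treats batch maxima and introduces the models that are compared, and Section 4 contains examples. The proofs occupy three appendices.

**2. Fluctuations of the passage time.** We make two assumptions on the weights.

ASSUMPTION 1. $Ee^{s|\omega|}<\infty$ for some $s>0$.

ASSUMPTION 2. $\omega$ has a bounded density.

Consider the symmetric random walk whose steps are distributed as $\omega_{11}-\omega_{12}$, and let $H$ be its first ascending ladder height. Define
$$
\rho:=\frac{EH^2}{2EH},\qquad c:=\frac{E(\omega-\mu)^3}{2\sigma^2}-\rho. \tag{3}
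$$
Write $d_W(X,Y)$ for the supremum of $|Ef(X)-Ef(Y)|$ over 1-Lipschitz functions $f$. Equivalently, $d_W(X,Y)$ is the infimum of $E|X-Y|$ over all couplings.

THEOREM 1. *Suppose Assumptions 1 and 2 hold and let $\delta>0$. There is a constant $C$, depending only on $\delta$ and the law of $\omega$, such that for all large $n$ and all $1\le k\le n^{1-\delta}$,*
$$
d_W\bigl(T(n,k)-\mu(n+k-1)-ck,\ \sigma\sqrt n\,\Lambda_k\bigr)\le(\log n)^C\bigl\{k^{7/6}n^{-1/6}+(nk)^{1/6}\bigr\}. \tag{4}
$$

PROOF. See Appendix C. □

COROLLARY 1. *Suppose Assumptions 1 and 2 hold. There is a constant $C'$ such that, if $k\to\infty$ and $k\le n^{1/2}(\log n)^{-C'}$, then*
$$
\frac{T(n,k)-\mu(n+k-1)-2\sigma\sqrt{nk}-ck}{\sigma n^{1/2}k^{-1/6}}\xrightarrow{d}\mathrm{TW}_2 .
$$

PROOF. After division by $n^{1/2}k^{-1/6}$, the right side of (4) is $(\log n)^C\{(k^2/n)^{2/3}+(k/n)^{1/3}\}$. This tends to zero if $C'>3C/4$. Now use (1). □

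COROLLARY 2. *Suppose Assumptions 1 and 2 hold. If $n^{3/7+\delta}\le k\le n^{1-\delta}$ for some $\delta>0$, then*
$$
ET(n,k)=\mu(n+k-1)+2\sigma\sqrt{nk}+ck+o(k).
$$

PROOF. The right side of (4) is $o(k)$, and so is $\sqrt n\,(E\Lambda_k-2\sqrt k)$ by Lemma 1(a) below. □

REMARK 1. The term $ck$ is negligible when $k=o(n^{3/7})$, in agreement with [3]. If $c\neq0$ and $k/n^{3/7}\to\infty$ within the range of Corollary 1, omitting it makes the normalized passage time diverge.

REMARK 2. The leading correction $2\sigma\sqrt{nk}$ depends on the weights only through their variance, as in Martin's theorem [16] on the limit shape near the axis. By (3), the next term depends on their whole distribution.

**3. Batch maxima.** From now on we take $\mu=0$ and $\sigma=1$, which is no loss of generality. Put
$$
\kappa=E\omega^3,\qquad \ell=n/k\ge n^\delta,\qquad K=\log n .
$$
We write $x\lesssim y$ or $x=\tilde O(y)$ if $|x|\le K^Cy$ for large $n$. The constants $C$ and $c_0>0$ may change from line to line. A quantity is *negligible* if it is $O(n^{-A})$ for every $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. The passage times below have second moments bounded by a power of $n$, so such complements can be discarded when taking expectations.

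3.1. *The law of one batch maximum.* Let $S$ and $S'$ be independent random walks with steps distributed as $\omega$. For a batch size $b$ and $e\in\{0,1\}$, define
$$
M=\max_{0\le i<b}\{S(i+e)-S'(i)\}+\rho .
$$
Given $x$ and $x'$, set $v=x-x'$, $v^+=\max(v,0)$ and
$$
\Psi_b(u)=\exp\Bigl\{-\frac{u(u-v)}{b}\Bigl(1-\frac{\kappa(x+x')}{2b}\Bigr)\Bigr\}. \tag{5}
$$

THEOREM 2. *Suppose Assumptions 1 and 2 hold and $b$ lies between two fixed positive powers of $n$. Uniformly for $|x|,|x'|\le K\sqrt b$ and $K^{21}\le u-v^+\le2K\sqrt b$,*
$$
P\{M>u\mid S(b)=x,\ S'(b)=x'\}=\Psi_b(u)\Bigl\{1+\tilde O\Bigl(\frac1{(u-v^+)\sqrt b}\Bigr)\Bigr\}.
$$

PROOF. See Appendix B. □

REMARK 3. When $\kappa=0$, (5) is the tail of the maximum of a Brownian bridge. In general, once $\rho$ has been added, the law of $M$ depends on the weights only through $\kappa$, up to the stated error. We therefore compare with a solvable model having the same skewness.

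3.2. *Hybrid models.* Let $b$ be the largest power of two not exceeding $\ell^{1/3}$. The *batches* are the intervals $((I-1)b,Ib]$, $I=1,2,\ldots$.

If $\kappa\ne0$, put $b'=\lceil4b/\kappa^2\rceil$ and $\theta=\operatorname{sign}(\kappa)\sqrt{b/b'}$. If $\kappa=0$, put $b'=b^3$ and $\theta=1/b$. In both cases
$$
\theta^2b'=b,\qquad 2\theta-\kappa=O(1/b).
$$
Let $\Gamma$ be the gamma process with standard exponential unit increments, and define
$$
L(t)=\theta\{\Gamma(t/\theta^2)-t/\theta^2\}.
$$
The first three cumulants of $L(t)$ are $0$, $t$ and $2\theta t$. On the grid $\theta^2\mathbb Z$, the process $L$ is a scaled exponential random walk with $b'$ steps in each batch.

For each row $j$, let $S_j(t)=\sum_{i\le t}\omega_{ij}$. Let $L_j$ be a copy of $L$ and $B_j$ a standard Brownian motion, coupled with $S_j$ as in Lemma 2 below. Different rows are independent. Put $e=1$ if $\theta>0$ and $e=0$ if $\theta<0$. For $0<t\le n$ and $m=\lceil t/\theta^2\rceil-1$, define
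$$
\begin{aligned}
Y_j^{(1)}(t)&=S_j(\lceil t\rceil)-S_{j+1}(\lceil t\rceil-1)+\rho,\\
Y_j^{(2)}(t)&=L_j(\theta^2(m+e))-L_{j+1}(\theta^2m)+|\theta| .
\end{aligned}
$$

A *path* is a sequence $\mathbf t=(t_1,\ldots,t_{k-1})$ with $0<t_1\le\cdots\le t_{k-1}\le n$. The time $t_j$ is its turn from row $j$ to row $j+1$. For $\alpha\in\{1,2\}^{k-1}$, the *weight* of the path is
$$
S_k(n)+\sum_{j=1}^{k-1}Y_j^{(\alpha_j)}(t_j),
$$
and $V_\alpha$ denotes the maximal weight. Summing along a lattice path row by row shows that
$$
V_{(1,\ldots,1)}=T(n,k)+(k-1)\rho. \tag{6}
$$
The variable $V_{(2,\ldots,2)}$ is essentially an extreme eigenvalue of a Laguerre ensemble. Theorem 1 is proved by changing the coordinates of $\alpha$ one at a time.

**4. Examples.**

4.1. *Values of the constant.* If $\varphi$ is the characteristic function of $\omega$, a formula of Siegmund [19] gives
$$
\rho=-\frac1\pi\int_0^\infty\log\Bigl\{\frac{1-|\varphi(t)|^2}{\sigma^2t^2}\Bigr\}\frac{dt}{t^2}.
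$$
The Gaussian value in the following table is Chernoff's constant [4] multiplied by $\sqrt2$. The other values follow from $\int_0^\infty t^{-2}\log(1+a^2t^2)\,dt=\pi a$.

| Weight distribution | $\rho$ | $c$ |
|---|---|---|
| Standard normal | $-\zeta(1/2)/\sqrt\pi$ | $\zeta(1/2)/\sqrt\pi\approx-0.824$ |
| Standard exponential | $1$ | $0$ |
| Minus a standard exponential | $1$ | $-2$ |
| Gamma with shape 2 and scale 1 | $2-2^{-1/2}$ | $2^{-1/2}-1$ |

The second line agrees with the exact centering $(\sqrt n+\sqrt k)^2$ in [12]. The third describes directed first-passage percolation with exponential site weights, and the fourth describes queues in series with Erlang service times.

4.2. *Summary.* Tracy–Widom fluctuations hold for general weights up to $k=n^{1/2}$, apart from a logarithmic factor. The full conjecture, in which $k$ may be comparable to $n$, remains open. Our assumptions also exclude lattice weights and weights with only finitely many moments, for which [3] should be consulted.

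## APPENDIX A: BROWNIAN MOTION

**A.1. Known results.** For $0=t_0\le t_1\le\cdots\le t_k=n$, write
$$
B(\mathbf t)=\sum_{j=1}^k\{B_j(t_j)-B_j(t_{j-1})\}.
$$

LEMMA 1. (a) ([2, 10, 15]) *The maximum of $B(\mathbf t)$ over real $\mathbf t$ has the law of $\sqrt n\,\Lambda_k$. Moreover $|E\Lambda_k-2\sqrt k|\le Ck^{-1/6}$, and hence, by Gaussian concentration, $|\Lambda_k-2\sqrt k|\le K$ w.o.p.*

(b) ([18]) *Let $F$ and $B$ be independent two-sided Brownian motions with drifts $\lambda>0$ and $0$. Put*
$$
F^+(x)=\sup_{y\le x}\{F(y)+B(x)-B(y)\},\qquad q=F^+-F .
$$
*Then $F^+-F^+(0)$ is a Brownian motion with drift $\lambda$, and each $q(x)$ is exponential with mean $1/\lambda$. There is a standard Brownian motion $B^*$, independent of $F^+-F^+(0)$, such that*
$$
q(x)=\sup_{y\ge x}\{B^*(y)-B^*(x)-F^+(y)+F^+(x)\}.
$$

(c) (Nazarov's inequality [5]) *Let $(X_1,\ldots,X_p)$, $p\ge2$, be a Gaussian vector with arbitrary means and all variances at least $w$. For every $x$ and $\gamma>0$,*
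$$
P(|\max_iX_i-x|\le\gamma)\le C\gamma\sqrt{(\log p)/w}.
$$

We also need the saddlepoint approximation for the density $p_r$ of $S(r)$ (Jensen [11], Chapter 2). It has relative error $O(1/r)$, uniformly for $|x|\le c_0r$. It applies because Assumptions 1 and 2 make the tilted densities uniformly square integrable for small tilts. Expanding the saddlepoint formula gives, for large $r$ and $|x|\le c_0r$,
$$
\log\{\sqrt{2\pi r}\,p_r(x)\}=-\frac{x^2}{2r}+\kappa\Bigl(\frac{x^3}{6r^2}-\frac{x}{2r}\Bigr)+O\Bigl(\frac{1+x^4/r^2}{r}\Bigr). \tag{7}
$$
By Stirling's formula, (7) also holds for the density of $L(r)$, with $2\theta$ in place of $\kappa$ and uniformly over bounded $\theta$.

**A.2. A strong invariance principle with matched skewness.** Fix a power of two $R\in[2n,4n)$.

LEMMA 2. *The processes $S$, $L$ and $B$ can be constructed together on $[0,R]$ with the following properties.*

(a) *W.o.p., $\sup_t|S(t)-B(t)|\lesssim1$ and $\sup_t|L(t)-B(t)|\lesssim1$.*

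(b) *W.o.p., $\max_I|S(Ib)-L(Ib)|\lesssim b^{-1/2}$.*

(c) *There is a $\sigma$-field $\mathcal C$ that determines the three processes at multiples of $b$. Given $\mathcal C$, their increments in different batches are independent. Within a batch, the increments of $S$, and likewise those of $L$, have their conditional law given their own batch sum.*

PROOF. Take an independent standard normal variable for the total over $[0,R]$, and one for each dyadic interval of length at least two. Define the total of each process by the quantile transform of the first variable. Given its increment $y$ over a dyadic interval of length $2r$, define its increments over the two halves as $y/2\pm D$. Here $D$ is the conditional quantile transform of the normal variable $Z$ attached to that interval. Complete $L$ and $B$ on unit intervals by independent bridges. Then (c) holds, with $\mathcal C$ generated by the variables for the total and for the intervals longer than $b$.

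We use the following observation. Suppose two densities are $1+o(1)$ times the standard normal density on $[-K^3,K^3]$, and give mass at most $e^{-c_0K^6}$ to its complement. Suppose their ratio on this interval is $1+O(\epsilon)$, where $n^{-C}\le\epsilon\le K^{-2}$. Then their quantile transforms of any $|Z|\le K$ differ by $O(\epsilon)$. Indeed, near such a point the distribution functions differ by $O(\epsilon)$ times the normal density.

W.o.p., every $Z$ satisfies $|Z|\le K$, and every increment $y$ with $r\ge K^{20}$ satisfies $|y|\le K\sqrt r$. For $S$, the conditional density of $D$ is $p_r(y/2+D)p_r(y/2-D)/p_{2r}(y)$. By (7), on $|D|\le K^3\sqrt r$ it is proportional to
$$
\exp\Bigl\{-\frac{D^2}{r}\Bigl(1-\frac{\kappa y}{2r}\Bigr)+O(K^{12}/r)\Bigr\}.
$$
Bernstein's inequality, the boundedness of $p_r$ and (7) for $p_{2r}(y)$ bound the mass of $|D|>K^3\sqrt{r/2}$ by $e^{-c_0K^6}$. The observation therefore gives
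$$
D=Z\sqrt{r/2}\,\Bigl(1+\frac{\kappa y}{4r}\Bigr)+\tilde O(r^{-1/2}). \tag{8}
$$
The same holds for $L$ with $2\theta$ in place of $\kappa$, while $D=Z\sqrt{r/2}$ for $B$.

By (7) and the observation, the totals of $S$ and $L$ differ by $\tilde O(R^{-1/2}+b^{-1})$, and each differs from the total of $B$ by $\tilde O(1)$. Suppose the increments of $S$ and $L$ over an interval of length $2r\ge2b$ differ by $\Delta$. By (8), their increments over either half differ by at most $\frac34|\Delta|+\tilde O(b^{-1/2})$. By induction, they differ by $\tilde O(b^{-1/2})$ over every dyadic interval of length at least $b$. Each $[0,Ib]$ is a union of $O(K)$ such intervals, which proves (b).

The same induction compares each of $S$ and $L$ with $B$, with error $\tilde O(1)$, down to length $K^{20}$. Oscillations over shorter intervals are $\tilde O(1)$ w.o.p. This proves (a). □

It follows that w.o.p., for both types $a\in\{1,2\}$ and all $j$ and $t$,
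$$
Y_j^{(a)}(t)=B_j(\lceil t\rceil)-B_{j+1}(\lceil t\rceil)+\tilde O(1). \tag{9}
$$

**A.3. Paths with many short segments.** Let $N_w(\mathbf t)$ be the number of $j\le k$ with $t_j-t_{j-1}\le w$. The next lemma shows that rewarding short segments has little effect on the maximum.

LEMMA 3. *If $1\le w\le\ell$ and $\eta=\sqrt w$, then, with the maximum over integer sequences,*
$$
E\max_{\mathbf t}\{B(\mathbf t)+\eta N_w(\mathbf t)\}\le2\sqrt{nk}+\tilde O(kw/\sqrt\ell).
$$

PROOF. Extend the $B_j$ to two-sided Brownian motions and put $\lambda=\ell^{-1/2}$. Let $F_0$ be an independent two-sided Brownian motion with drift $\lambda$ and $F_0(0)=0$. Define $F_j=F_{j-1}^+$, using $B_j$ in Lemma 1(b), and put $q_j=F_j-F_{j-1}$. Then
$$
EF_k(n)=\lambda n+k/\lambda=2\sqrt{nk}.
$$

For $x\in\{0,\ldots,n\}$, let $G_j(x)$ be the best weight, rewards included, from time $x$ to time $n$ using rows $j+1,\ldots,k$. Thus $G_k(n)=0$ and $G_k(x)=-\infty$ for $x<n$. Set
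$$
U_j=\max_x\{F_j(x)+G_j(x)\}.
$$
The maximum in the lemma is at most $U_0$, and $U_k=F_k(n)$. Also $U_{j-1}\le U_j+\eta I(D_j)$, where $D_j$ is the event that some integers $y\le x\le y+w$ satisfy
$$
F_{j-1}(y)+B_j(x)-B_j(y)+G_j(x)\ge U_j-\eta .
$$
It suffices to prove $P(D_j)\lesssim\lambda\eta$.

On $D_j$, this point $x$ satisfies $F_j(x)+G_j(x)\ge U_j-\eta$ and
$$
q_j(x)\le\eta+\{B_j(x)-B_j(y)\}-\{F_{j-1}(x)-F_{j-1}(y)\}.
$$
Partition $\{0,\ldots,n\}$ into intervals $J$ of length $d=\lceil K^2w\rceil$, the last possibly shorter, with right endpoints $r_J$. Let
$$
A_J=\Bigl\{\max_{x\in J}(F_j+G_j)(x)\ge U_j-\eta\Bigr\}.
$$
The Brownian modulus of continuity shows that, outside an event of negligible probability, $D_j$ implies $A_J\cap\{q_j(r_J)\le CK^2\eta\}$ for some $J$.

The function $G_j$ is independent of $F_j$ and $q_j$. The event $A_J$ is decreasing in the unit increments of $F_j$ to the right of $r_J$. By Lemma 1(b), the event $\{q_j(r_J)\le z\}$ is increasing in them. Apart from these increments, the two events depend on independent randomness. Harris's inequality gives
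$$
P(A_J\cap\{q_j(r_J)\le z\})\le P(A_J)\,\lambda z .
$$

It remains to show that $\sum_JP(A_J)=O(1)$. Add to $F_j$ a trapezoidal function equal to $2\eta$ on $J$ and vanishing at distance $d$ from $J$. On $A_J$, the maximizer of the shifted $F_j+G_j$ lies within $d$ of $J$. The shift has Cameron–Martin norm $O(1/K)$, so its likelihood ratio is bounded above and below w.o.p. Hence $P(A_J)$ is at most $C$ times the probability that the unshifted maximizer lies within $d$ of $J$, plus a negligible term. The sum of these probabilities over $J$ is bounded. □

## APPENDIX B: PROOF OF THEOREM 2

Put $W=S-S'$ and $r=b-1$. We first prove the following statement. If $|x|,|x'|\le2K\sqrt r$ and $K^{20}\le u-v^+\le3K\sqrt r$, then, with $y=u-v$,
$$
P\Bigl\{\max_{i\le r}W(i)>u\Bigm|S(r)=x,\ S'(r)=x'\Bigr\}=\Psi_r(u+\rho)\bigl\{1+\tilde O(y^{-1}r^{-1/2})\bigr\}. \tag{10}
$$

**B.1. Reflection.** Let $P_0$ be the conditional law in (10). Let $\hat P$ be the law conditioned instead on the endpoints
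$$
\hat x=x'+u+\rho,\qquad\hat x'=x-u-\rho .
$$
Under $\hat P$ we have $W(r)=u+y+2\rho$. By (7),
$$
\frac{p_r(\hat x)p_r(\hat x')}{p_r(x)p_r(x')}=\Psi_r(u+\rho)\{1+\tilde O(1/r)\}\ge e^{-CK^2}. \tag{11}
$$

Under either conditional law, the first $r-1$ steps have density at most $e^{CK^2}$ with respect to their unconditional law, and the steps are exchangeable. Let $\mathcal E$ be the event that, for every $m$, each increment of $S$ or $S'$ over $m$ steps is at most $K^4\sqrt m$ in absolute value. Bernstein's inequality shows that $\mathcal E$ fails with probability at most $e^{-c_0K^4}$ under both laws.

Let $\tau$ be the first time that $W>u$, and put
$$
s=r-\tau,\qquad a=x-S(\tau),\qquad a'=x'-S'(\tau),\qquad \xi=W(\tau)-u-\rho .
$$
Then
$$
\hat x-S(\tau)=a'-\xi,\qquad \hat x'-S'(\tau)=a+\xi,\qquad a'-a=y+\rho+\xi .
$$
Define the event
$$
\Omega=\{\tau<r,\ |\xi|\le3K^4,\ |a|,|a'|\le4K^4\sqrt s\},
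$$
which is determined at time $\tau$. Under both laws, $\mathcal E\cap\{\tau\le r\}$ implies $\Omega$. On $\Omega$ we have $y\le12K^4\sqrt s$, and so $s\ge K^{32}/144$.

The strong Markov property gives
$$
P_0(\Omega)=\frac{p_r(\hat x)p_r(\hat x')}{p_r(x)p_r(x')}\,\hat E\Bigl[\frac{p_s(a)p_s(a')}{p_s(a+\xi)p_s(a'-\xi)};\,\Omega\Bigr].
$$
By (7), the ratio inside the expectation equals $1-\xi y/s+O(K^{16}/s)$ on $\Omega$. In view of (11), the statement (10) will follow from the two estimates
$$
\hat E[1/s;\Omega]\lesssim y^{-1}r^{-1/2},\qquad \hat E[\xi y/s;\Omega]\lesssim y^{-1}r^{-1/2}. \tag{12}
$$

**B.2. The first estimate.** On $\mathcal E$, under $\hat P$, the inequality $s\le m$ implies $\max_iW(i)\le W(r)+2K^4\sqrt m$. By time reversal, the latter event has the same probability as
$$
\Bigl\{\min_iW(i)\ge-2K^4\sqrt m\Bigr\}.
$$
Consider only the first $r_0=\lfloor r/K^{12}\rfloor$ steps. By (7), their density under $\hat P$ with respect to the unconditional law is bounded when $|S(r_0)|,|S'(r_0)|\le K^4\sqrt{r_0}$. A centered walk with finite variance stays above $-z$ for $r_0$ steps with probability at most $C(1+z)/\sqrt{r_0}$ (Lawler and Limic [14], Section 5.1). Hence
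$$
\hat P(s\le m)\lesssim\sqrt{m/r}\qquad\text{for }m\ge1 .
$$
Summing over dyadic $m\ge y^2/(144K^8)$ proves the first estimate in (12).

**B.3. The second estimate.** For $z\ge0$, let $\chi(z)+\rho$ be the expected overshoot of the unconditioned walk $W$ over the level $z$. For $z<0$, put $\chi(z)=-z-\rho$. The ladder height $H$ has a density and an exponential moment. Stone's renewal theorem [20] and Wald's identity therefore give $|\chi(z)|\le Ce^{-c_0z}$ for $z\ge0$. Consequently, for $z\ge0$,
$$
E\chi(z-W(1))=\chi(z),\qquad E|\chi(z-W(1))|\le Ce^{-c_0z}. \tag{13}
$$

Put $z_i=u-W(i)$ and $N_i=\chi(z_i)\,y/(r-i)$. Then $N_\tau=\xi y/s$, and $N_0$ is negligible because $u\ge K^{20}$. Let $\tau'$ be the first $i$ at which one of the following occurs:
$$
W(i)>u,\qquad r-i<K^{30},\qquad \max\{|\hat x-S(i)|,|\hat x'-S'(i)|\}>K^4\sqrt{r-i}.
$$
Under $\hat P$ we have $\tau'=\tau$ on $\mathcal E$. By the Cauchy–Schwarz inequality, $\hat EN_{\tau'}$ differs negligibly from $\hat E[\xi y/s;\Omega]$.

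Suppose $i<\tau'$ and put $m=r-i$. Then $y\le2K^4\sqrt m$. By (7), the conditional law of the next pair of steps has density $1+\tilde O(m^{-1/2})$ with respect to its unconditional law, as long as both steps are at most $K^9$ in absolute value. For larger steps this density is at most $e^{CK^8}$, so by Assumption 1 they contribute negligibly. It follows from (13) that, apart from a negligible term,
$$
\bigl|\hat E[N_{i+1}-N_i\mid\text{first $i$ steps}]\bigr|\lesssim ym^{-3/2}I(z_i\le K^2)\lesssim\frac{I(z_i\le K^2)}{r-i}.
$$

From any position with $z_i\le K^2$, the unconditioned walk crosses $u$ within $K^4$ steps with probability at least $c_0$. Thus the number of such visits before time $\min(\tau,r)$ exceeds $K^8$ with probability at most $e^{-c_0K^4}$. By the density bound in Section B.1, the same is true under $\hat P$. Summing the conditional increments up to $\tau'$ gives
$$
|\hat EN_{\tau'}|\lesssim\hat E[1/s;\Omega]
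$$
up to a negligible term. This proves the second estimate in (12), and hence (10).

**B.4. The ends of the batch.** If $e=1$, let $\zeta$ be the first step of $S$. If $e=0$, let it be step $b$ of $S$. Let $\zeta'$ be step $b$ of $S'$. Then $M-\rho-e\zeta$ is the maximum of a walk with $r$ steps, formed from the remaining weights and distributed as $W$.

Given $S(b)=x$ and $S'(b)=x'$, we have $|\zeta|,|\zeta'|\le K^4$ except with probability $e^{-c_0K^4}$. Condition also on $\zeta$ and $\zeta'$, and apply (10) at level $u-\rho-e\zeta$ with endpoints $x-\zeta$ and $x'-\zeta'$. The logarithm of the resulting factor $\Psi_r$ equals $\log\Psi_b(u)$, plus a linear function of $(\zeta,\zeta')$ with coefficients $\tilde O(b^{-1/2})$, plus $\tilde O(1/b)$. By exchangeability, the conditional means of $\zeta$ and $\zeta'$ are $x/b$ and $x'/b$, which are $\tilde O(b^{-1/2})$. Averaging over $\zeta$ and $\zeta'$ therefore adds a relative error $\tilde O(1/b)$. This is within the error stated in the theorem. □

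## APPENDIX C: PROOF OF THEOREM 1

Put $g=K\sqrt b$ and
$$
\epsilon_n=k\ell^{-1/6}+(nk)^{1/6}=k^{7/6}n^{-1/6}+(nk)^{1/6}.
$$
Let $Y_j^0(t)$ be the value of $S_j-S_{j+1}$ at the left endpoint of the batch containing $t$. W.o.p., all batch sums are at most $g$ in absolute value and
$$
|Y_j^{(a)}(t)-Y_j^0(t)|\le g\qquad\text{for all }a,\ j\text{ and }t. \tag{14}
$$

**C.1. Short segments in nearly optimal paths.** Fix $\alpha$. For $2\le i\le k-1$, let $\mathcal B_i$ be the event that some path with $t_i-t_{i-1}\le b$ has weight at least $V_\alpha-26g$.

LEMMA 4. *Uniformly in $\alpha$, $\sum_iP(\mathcal B_i)\lesssim\epsilon_n$.*

PROOF. Let $\mathbf t^*$ be an optimal path, and let $\lceil\mathbf t^*\rceil$ be its coordinatewise ceiling, completed by $t_0=0$ and $t_k=n$. Take $w=\ell^{2/3}$. By (9) and Lemma 1(a),
$$
EB(\lceil\mathbf t^*\rceil)\ge2\sqrt{nk}-C\sqrt n\,k^{-1/6}-\tilde O(k).
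$$
Comparing this with Lemma 3 gives
$$
EN_w(\lceil\mathbf t^*\rceil)\lesssim k\sqrt{w/\ell}+\frac{k+\sqrt n\,k^{-1/6}}{\sqrt w}\lesssim\epsilon_n. \tag{15}
$$

Now fix $i$. Row $i$ enters the weight only through $Y_{i-1}$ and $Y_i$, and w.o.p. it contributes
$$
B_i(\lceil t_i\rceil)-B_i(\lceil t_{i-1}\rceil)+\tilde O(1).
$$
Let $\Phi(\mathbf t)$ be the weight with this contribution removed, so that $\Phi$ is independent of $B_i$. Define
$$
X_0=\max_{t_i-t_{i-1}\le b}\Phi(\mathbf t),\qquad
X_1=\max_{\lceil t_i\rceil-\lceil t_{i-1}\rceil>w}\bigl\{\Phi(\mathbf t)+B_i(\lceil t_i\rceil)-B_i(\lceil t_{i-1}\rceil)\bigr\}.
$$
If $\mathcal B_i$ occurs and $\lceil t_i^*\rceil-\lceil t_{i-1}^*\rceil>w$, then $|X_1-X_0|\lesssim\sqrt b$ outside an event of negligible probability. Given $\Phi$, the variable $X_0$ is constant, and $X_1$ is the maximum of at most $n^2$ Gaussian variables with variances at least $w$. By Lemma 1(c), this event has probability $\tilde O(\sqrt{b/w})=\tilde O(\ell^{-1/6})$. Sum over $i$ and add (15). □

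**C.2. Changing one turn.**

LEMMA 5. *Let $3\le j\le k-2$. Let $V^1$ and $V^2$ be obtained from $V_\alpha$ by setting $\alpha_j=1$ and $\alpha_j=2$, respectively. Then*
$$
d_W(V^1,V^2)\lesssim b^{-1/2}+P(\mathcal B_{j-1})+P(\mathcal B_j)+P(\mathcal B_{j+1}).
$$

PROOF. Let $\mathcal G$ be generated by all rows other than $j$ and $j+1$, together with the $\sigma$-fields $\mathcal C$ of these two rows. Define a coarse weight by using $Y_i^0$ at the three turns $i=j-1,j,j+1$. This weight is $\mathcal G$-measurable.

Call a path a *candidate* if its coarse weight is within $6g$ of the largest coarse weight. On (14), the optimal paths for $V^1$ and $V^2$ are candidates, and every candidate has weight at least $V_\alpha-12g$. Let $\mathcal I_i$ be the set of batches that contain $t_i$ for some candidate $\mathbf t$. Let $\mathcal A\in\mathcal G$ be the event that $\mathcal I_j$ is disjoint from $\mathcal I_{j-1}\cup\mathcal I_{j+1}$ and does not include the batch containing $n$.

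*Step 1: on (14), the failure of $\mathcal A$ implies $\mathcal B_{j-1}\cup\mathcal B_j\cup\mathcal B_{j+1}$.* If $\mathcal I_j$ includes the batch containing $n$, then $\mathcal B_{j+1}$ occurs. Otherwise, for $i=j$ or $i=j+1$, there are candidates $\mathbf t$ and $\mathbf t'$ with $t_{i-1}$ and $t_i'$ in the same batch $I$. If $t_i\in I$ then $\mathcal B_i$ occurs, and if $t_{i-2}\in I$ then $\mathcal B_{i-1}$ occurs.

In the remaining case, $t_i$ lies to the right of $I$ and $t_{i-2}$ to its left. Then $(t_1',\ldots,t_{i-1}',t_i,\ldots,t_{k-1})$ is a path, and its weight is at most $V_\alpha$. Weights are additive over turns, so the complementary sequence $(t_1,\ldots,t_{i-1},t_i',\ldots,t_{k-1}')$ has formal weight at least $V_\alpha-24g$. Replacing $t_{i-1}$ by $t_i'$ in this sequence costs at most $2g$. The result is a path whose turns $i-1$ and $i$ coincide, so $\mathcal B_i$ occurs.

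By (9), $|V^1-V^2|\lesssim1$ w.o.p. The complement of $\mathcal A$ therefore contributes no more than the bound in the lemma.

*Step 2: reduction to independent batch maxima.* Work on $\mathcal A$, and assume that the batch sums are at most $g$ in absolute value and satisfy Lemma 2(b). Enlarge $\mathcal G$ to $\mathcal G'$ by revealing the increments of rows $j$ and $j+1$ in all batches outside $\mathcal I_j$. For $I\in\mathcal I_j$ and $a\in\{1,2\}$, put
$$
M_I^a=\max_{t\in I}\{Y_j^{(a)}(t)-Y_j^0(t)\}.
$$
Let $A_I$ be the value of $Y_j^0$ on $I$, plus $S_k(n)$, plus the best total over all the other turns. In this maximization $t_{j-1}$ must lie in a batch of $\mathcal I_{j-1}$ to the left of $I$, and $t_{j+1}$ in a batch of $\mathcal I_{j+1}$ to its right. Then $A_I$ is $\mathcal G'$-measurable, and on (14)
$$
V^a=Z^a:=\max_{I\in\mathcal I_j}(A_I+M_I^a).
$$
Indeed, each term on the right is the weight of a path, and the optimal path is a candidate. By Lemma 2(c), for each fixed $a$ the variables $M_I^a$ are independent given $\mathcal G'$.

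*Step 3: comparison of the conditional laws.* Let $v_I$ be the increment of $S_j-S_{j+1}$ over $I$. Theorem 2 applies directly to $M_I^1$.

It also applies to $M_I^2$, after scaling by $|\theta|$, with batch size $b'$ and weights equal to $\operatorname{sign}(\theta)$ times a centered standard exponential. For these weights the steps of $W$ have the Laplace distribution, so the ladder height is standard exponential and the constant $\rho$ equals $1$. After scaling, the resulting formula is (5) with $2\theta$ in place of $\kappa$. By Lemma 2(b), the batch sums and the level are perturbed by $\tilde O(b^{-1/2})$. Since $2\theta-\kappa=O(1/b)$, these changes alter $\log\Psi_b$ by $\tilde O(1/b)$.

Put $z_0=\max_I(A_I+v_I^+)$, and let $Q_I^a(z)=P(A_I+M_I^a>z\mid\mathcal G')$. Suppose $K^{22}\le z-z_0\le g$. For every $I$ we have $z-A_I-v_I^+\ge z-z_0$, and if this quantity exceeds $g$ then both $Q_I^a(z)$ are negligible. Hence, up to a negligible term,
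$$
|Q_I^1(z)-Q_I^2(z)|\le\beta(z)\min\{Q_I^1(z),Q_I^2(z)\},\qquad \beta(z)\lesssim\frac1{(z-z_0)\sqrt b}.
$$
Interpolate linearly between $Q^1$ and $Q^2$. For any numbers $Q_I\in[0,1]$ we have $\sum_IQ_I\prod_{J\ne I}(1-Q_J)\le1$. The conditional distribution functions $\prod_I\{1-Q_I^a(z)\}$ of $Z^1$ and $Z^2$ therefore differ by at most $\beta(z)$ plus a negligible term. The integral of this bound over $K^{22}\le z-z_0\le g$ is $\tilde O(b^{-1/2})$.

For $|z-z_0|\le K^{22}$, both distribution functions are $\tilde O(b^{-1/2})$. To see this, apply Theorem 2 at $z_0+K^{22}$ to a batch attaining $z_0$. Finally, $Z^1$ and $Z^2$ lie in $[z_0-K^{22},z_0+g]$ w.o.p., because a batch maximum is at least its first and last terms and at most $g$.

Integrating the difference of the distribution functions shows that the contribution of $\mathcal A$ to $|Ef(V^1)-Ef(V^2)|$ is $\tilde O(b^{-1/2})$ for every 1-Lipschitz $f$. □

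**C.3. The solvable model.** Let $\lambda_{\max}(N)$ and $\lambda_{\min}(N)$ be the extreme points of the Laguerre ensemble with $k$ points and density proportional to
$$
\prod_{i<j}(x_i-x_j)^2\prod_ix_i^{N-k}e^{-x_i}.
$$
We use two identities for standard exponential weights.

- The last-passage time in an $N\times k$ rectangle has the law of $\lambda_{\max}(N)$ (Johansson [12]).
- The minimum of $\sum_{i=1}^m\omega_{i,j_i}$ over $1\le j_1\le\cdots\le j_m\le k$ has the law of $\lambda_{\min}(m+k-1)$ (Draief, Mairesse and O'Connell [6]; see also [17]).

LEMMA 6. $d_W(V_{(2,\ldots,2)}-\theta k,\ \sqrt n\,\Lambda_k)\lesssim\epsilon_n$.

PROOF. We first show that, for $c_0n\le N\le n^C$,
$$
d_W\bigl(\lambda_{\max}(N)-N-k,\sqrt N\Lambda_k\bigr)+d_W\bigl(N+k-\lambda_{\min}(N),\sqrt N\Lambda_k\bigr)\lesssim\sqrt k. \tag{16}
$$
Let $a_i^2$ and $\beta_i^2$ be independent gamma variables with shapes $N-i+1$ and $k-i$, and set $\beta_0=\beta_k=0$. By Dumitriu and Edelman [7], the Laguerre ensemble is the spectrum of the tridiagonal matrix $\mathsf L$ with diagonal $a_i^2+\beta_{i-1}^2$ and off-diagonal $a_i\beta_i$. The Gaussian unitary ensemble is the spectrum of the tridiagonal matrix $\mathsf H$ with independent standard normal diagonal $Z_i$ and off-diagonal $\beta_i$.

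Couple $a_i^2$ with $Z_i$ by the quantile transform. Then w.o.p., for $1\le i\le k$,
$$
a_i^2=N-i+\sqrt N Z_i+\tilde O(\sqrt k),\qquad |a_i-\sqrt N|\le i/\sqrt N+K,
$$
and also $|\beta_i-\sqrt{k-i}|\le K$ and $|Z_i|\le K$.

Put $\mathsf E=\mathsf L-(N+k)\mathsf I-\sqrt N\,\mathsf H$, $d_1=k$, and $d_i=i$ for $i\ge2$. For a unit vector $\mathbf x$, these bounds give
$$
|\mathbf x^T\mathsf E\mathbf x|\le C\sum_id_ix_i^2+\tilde O(\sqrt k)
$$
and
$$
|\mathbf x^T\mathsf H\mathbf x|\le\sum_i(\beta_{i-1}+\beta_i+|Z_i|)x_i^2\le2\sqrt k+3K-\frac1{2\sqrt k}\sum_id_ix_i^2 .
$$
Hence
$$
|\mathbf x^T\mathsf E\mathbf x|\le C\sqrt k\,\bigl(2\sqrt k-|\mathbf x^T\mathsf H\mathbf x|\bigr)+\tilde O(\sqrt k).
$$
Since $N/k\to\infty$, the functions $s\mapsto\sqrt N s\pm C\sqrt k(2\sqrt k-|s|)$ are increasing. By Lemma 1(a) and symmetry, the extreme eigenvalues of $\mathsf H$ are $\pm2\sqrt k+O(K)$ w.o.p. The variational characterization of extreme eigenvalues now gives (16).

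Put $n'=\lceil n/\theta^2\rceil$. In $V_{(2,\ldots,2)}$ we may replace $S_k(n)$ by $L_k(\theta^2n')$ at a cost $\tilde O(1)$. If $\theta>0$, the first identity shows that the result has the law of
$$
\theta\{\lambda_{\max}(n')-n'\}.
$$
If $\theta<0$, the last step always lies in row $k$. Omitting it costs $\tilde O(1)$, and the second identity shows that the result has the law of
$$
|\theta|\{n'-1-\lambda_{\min}(n'+k-2)\}+|\theta|(k-1).
$$
In both cases, (16) shows that this is within $\tilde O(\sqrt k+k\ell^{-1/2})$ of $\theta k+\sqrt n\,\Lambda_k$ in the distance $d_W$. Finally, $\sqrt k\le k\ell^{-1/6}+\ell^{1/6}\le\epsilon_n$. □

PROOF OF THEOREM 1. Let the coordinates of $\alpha$ be independent of each other and of the rows, each equal to $2$ with probability $p$. For a 1-Lipschitz function $f$,
$$
\frac{d}{dp}Ef(V_\alpha)=\sum_{j=1}^{k-1}E\{f(V^2)-f(V^1)\},
$$
where in the $j$th term $V^1$ and $V^2$ are defined as in Lemma 5. The at most three terms not covered by Lemma 5 are $\tilde O(1)$ by (9). By Lemmas 4 and 5, the whole sum is
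$$
\tilde O(kb^{-1/2}+\epsilon_n)=\tilde O(\epsilon_n).
$$
Integrating over $p\in[0,1]$ and using (6) gives
$$
d_W\bigl(T(n,k)+(k-1)\rho,\ V_{(2,\ldots,2)}\bigr)\lesssim\epsilon_n .
$$
Now apply Lemma 6 and note that $\theta k-(k-1)\rho=ck+O(1+k/b)$. □
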